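\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\w}{\omega}
\newcommand{\NN}{\omega^\omega}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sm}{\setminus}
\newcommand{\as}{\subseteq^*}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title[Reaping below splitting]
{A reaping number below the splitting number is $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
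We prove in ZFC that $\fr<\fs$ implies $\fr=\fu=\aleph_1$. Thus
$\aleph_1<\fu<\fs$ is inconsistent, and if there are simple $P$-points of two
different characters, then the smaller character is $\aleph_1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BS87} Blass and Shelah constructed a model in which the ultrafilter
number $\fu$, and hence the reaping number $\fr$, is smaller than the splitting
number $\fs$. They also took up Nyikos's question whether there can be simple
$P$-points of two different characters, a situation which implies $\fu<\fs$.
Dow found a gap in their argument for the characters $\aleph_1$ and $\aleph_2$,
and the consistency of this case was established by Br\"auninger and
Mildenberger \cite{BrM}.

In these models $\fu=\aleph_1$. This leaves the problem whether the smaller
cardinal can be raised. Is $\aleph_1<\fu<\fs$ consistent? Can there be, for
instance, a simple $P_{\aleph_2}$-point together with a simple
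$P_{\aleph_3}$-point? The weaker inequalities $\fu<\fd$ and $\fb<\fs$ can be
realized by arbitrary uncountable regular cardinals \cite{BS89, BF}, so one
might expect that only a suitable forcing technique is missing.

We show that both questions have a negative answer. It is a theorem of ZFC that
$$\fr>\aleph_1\quad\text{implies}\quad \fs\le\fr .$$
Apart from the basic inequalities between cardinal characteristics, the only
result used without proof is the existence of Todorcevic's function $\rho$.

\section{Preliminaries}

All ultrafilters are nonprincipal ultrafilters on $\w$. The symbols $\as$ and
$\le^*$ denote inclusion and inequality with finitely many exceptions. We write
$f\le_\U g$ if $\{n: f(n)\le g(n)\}\in\U$, and similarly for $<_\U$. A subfamily
of $\U$ \emph{generates} $\U$ if each set in $\U$ almost contains one of its
members. The least size of such a family is the \emph{character} of $\U$, and
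$\fu$ is the least character of an ultrafilter.

A set $A$ \emph{splits} an infinite set $X$ if $X\cap A$ and $X\sm A$ are both
infinite. The cardinal $\fs$ is the least size of a family of sets such that
each infinite set is split by one of them. The cardinal $\fr$ is the least size
of an \emph{unsplittable} family, that is, a family of infinite sets such that
no single set splits all of them. As usual, $\fb$ and $\fd$ are the least sizes
of an unbounded and of a cofinal subset of $(\NN,\le^*)$. The cardinal $\fb$ is
regular, and
$$\aleph_1\le\fb\le\fr\le\fu,\qquad \fs\le\fd;$$
see \cite{Blass}.

\begin{definition}
Let $\kappa$ be an uncountable regular cardinal and $\U$ an ultrafilter.
\begin{enumerate}
\item $\U$ is a \emph{$P_\kappa$-point} if for each $\cF\subseteq\U$ of size
$<\kappa$ there is a set in $\U$ which is almost contained in all members of
$\cF$.
\item $\U$ is a \emph{simple $P_\kappa$-point} if it is generated by a
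$\as$-decreasing sequence of length $\kappa$.
\item A \emph{coarsening} of $\U$ is an ultrafilter of the form
$\pi(\U)=\{A:\pi^{-1}[A]\in\U\}$, where $\pi\in\NN$ is nondecreasing and
unbounded.
\end{enumerate}
\end{definition}

A simple $P_\kappa$-point is a $P_\kappa$-point of character $\kappa$. If the
sets $U_\xi$ generate $\U$, then the sets $\pi[U_\xi]$ generate $\pi(\U)$. Hence
coarsenings of simple $P_\kappa$-points are simple $P_\kappa$-points.

For an infinite $X\subseteq\w$, let $\nu_X(n)$ be the least element of $X$ which
is $\ge n$. The function $\nu_X$ is nondecreasing, and $X\as Y$ implies
$\nu_Y\le^*\nu_X$.

\begin{lemma}[folklore]\label{folk}
\
\begin{enumerate}
\item Let $F$ be an unbounded family of nondecreasing functions, let
$X\subseteq\w$ be infinite, and let $h\in\NN$. Then there is $f\in F$ such that
$h(n)<f(n)$ for infinitely many $n\in X$.
\item If $\U$ has character $<\fd$ and $F\subseteq\NN$ has size $<\fd$, then
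there is $g$ such that $f<_\U g$ for all $f\in F$.
\item For each ultrafilter $\W$ and each $g\in\NN$ there is a nondecreasing
unbounded $\pi$ such that $\pi[X]\in\pi(\W)$ for all infinite $X$ with
$\nu_X\le_\W g$.
\item If $\fb<\fd$, then there is a $\as$-decreasing sequence
$\langle T_\xi:\xi<\fb\rangle$ of infinite sets such that
$\{\nu_{T_\xi}:\xi<\fb\}$ is unbounded.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise $f\le f\circ\nu_X\le^* h\circ\nu_X$ for all $f\in F$.

(2) Fix a generating family of size $<\fd$. Choose a nondecreasing $g$ such that
$g\not\le^* f\circ\nu_U$ for all $f\in F$ and all generators $U$. If
$g\le_\U f$ for some $f\in F$, then $g\le f$ at almost all points of some
generator $U$. This gives $g\le g\circ\nu_U\le^* f\circ\nu_U$, a contradiction.

(3) Partition $\w$ into consecutive finite intervals $I_i$ such that
$g(n)\le\max I_{i+1}$ for $n\in I_i$. For one of the two parities, the union $E$
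of the intervals $I_i$ with $i$ of that parity belongs to $\W$. Take $\pi$
constant on $I_i\cup I_{i+1}$ for each such $i$. If $n\in E$ and
$\nu_X(n)\le g(n)$, then $\pi(n)=\pi(\nu_X(n))\in\pi[X]$.

(4) Let $\langle f_\xi:\xi<\fb\rangle$ be an unbounded $\le^*$-increasing
sequence of nondecreasing functions, and let $g$ be nondecreasing with
$g\not\le^* f_\xi$ for all $\xi$. The sets $T_\xi=\{n:f_\xi(n)<g(n)\}$ are
infinite and $\as$-decreasing, and $f_\xi\le g\circ\nu_{T_\xi}$. If $h$ bounded
all $\nu_{T_\xi}$, then $g\circ h$ would bound all $f_\xi$.
\end{proof}

The following property of ultrafilters drives the proof.

\begin{definition}
An ultrafilter $\U$ is \emph{clustered} if for each $f\in\NN$ there is
$g\in\NN$ such that
$$\{t: U\cap[f(t),g(t))\ne\emptyset\}\in\U\quad\text{for all }U\in\U .$$
\end{definition}

The displayed condition says that $\nu_U\circ f<_\U g$ for all $U\in\U$. It
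remains true if $g$ is increased.

\begin{lemma}\label{clustered}
Ultrafilters of character $<\fd$ are clustered, and so are $P_{\fb^+}$-points.
\end{lemma}
\begin{proof}
Let $f$ be given. If $\U$ has character $<\fd$, take a generating family of
size $<\fd$ which is closed under finite modifications, and apply
Lemma~\ref{folk}(2) to the functions $\nu_U\circ f$ with $U$ in this family.

Now let $\U$ be a $P_{\fb^+}$-point. By increasing $f$ we may assume that
$f(t)\ge t$ for all $t$. Let $\{g_\xi:\xi<\fb\}$ be an unbounded family of
nondecreasing functions. If no $g_\xi$ is as required, there are
$U_\xi,V_\xi\in\U$ such that $g_\xi(t)\le\nu_{U_\xi}(f(t))$ for $t\in V_\xi$.
Take $X\in\U$ almost contained in all $U_\xi$ and all $V_\xi$. Then for each
$\xi$ we have $g_\xi(t)\le\nu_X(f(t))$ for almost all $t\in X$, contrary to
Lemma~\ref{folk}(1).
\end{proof}

Nyikos \cite{Ny} proved that the character of a simple $P$-point is either $\fb$
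or $\fd$, and the second half of the last proof adapts one of his arguments
(see \cite{BM}). Blass and Mildenberger \cite{BM} showed that $\fr<\fs$ leaves
room for at most two near coherence classes of ultrafilters. We will see, by
arguments close to theirs, that if $\aleph_1<\fr<\fs$, then every ultrafilter
has a coarsening which is a clustered $P_{\aleph_2}$-point. The main step is to
find, in ZFC, an ultrafilter with no such coarsening.

\section{The main construction}

\begin{definition}
A \emph{$\rho$-function} is a map which assigns a natural number
$\rho(\alpha,\beta)$ to each pair $\alpha<\beta<\w_1$, so that
\begin{enumerate}
\item[(a)] the set $\{\alpha<\beta:\rho(\alpha,\beta)\le k\}$ is finite for all
$\beta<\w_1$ and $k\in\w$,
\end{enumerate}
and for all $\alpha<\beta<\gamma<\w_1$,
\begin{enumerate}
\item[(b)] $\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\}$,
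\item[(c)] $\rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}$.
\end{enumerate}
Given such a map, let $\I_\rho$ consist of the sets $T\subseteq\w$ for which
there is $n:\w_1\to\w$ such that for all $\beta<\gamma<\w_1$,
$$\rho(\beta,\gamma)\in T\quad\text{implies}\quad
\rho(\beta,\gamma)\le\max\{n(\beta),n(\gamma)\}.$$
\end{definition}

Todorcevic \cite{T87} proved in ZFC that $\rho$-functions exist; see also
\cite[\S3.1]{Walks}. The family $\I_\rho$ is modelled on the dual of the filter
which he associates with a coherent tree in \cite{Lip}. It is a proper ideal by
the counting argument familiar from Hausdorff's gap.

\begin{lemma}\label{ideal}
Let $\rho$ be a $\rho$-function.
\begin{enumerate}
\item $\I_\rho$ is a proper ideal containing the finite sets.
\item If $\pi\in\NN$ is nondecreasing and unbounded, then $\pi\circ\rho$ is a
$\rho$-function, and $\pi^{-1}[T]\in\I_\rho$ for each $T\in\I_{\pi\circ\rho}$.
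\end{enumerate}
\end{lemma}
\begin{proof}
(1) The family is closed under subsets. Finite sets have constant witnesses, and
the maximum of witnesses for two sets is a witness for their union. Any
$n:\w_1\to\w$ takes some value $k$ on an uncountable set $Z$. Pick $\gamma\in Z$
with $Z\cap\gamma$ infinite. By (a) there is $\beta\in Z\cap\gamma$ with
$\rho(\beta,\gamma)>k$. Thus $\w\notin\I_\rho$.

(2) Property (a) is preserved because $\pi$ is finite-to-one, and (b) and (c)
because $\pi$ is nondecreasing. If $n$ witnesses that $T\in\I_{\pi\circ\rho}$,
choose $n'(\beta)$ so that $\pi(k)>n(\beta)$ for all $k>n'(\beta)$. Then $n'$
witnesses that $\pi^{-1}[T]\in\I_\rho$.
\end{proof}

\begin{theorem}\label{meets}
Let $\rho$ be a $\rho$-function. Every clustered $P_{\aleph_2}$-point contains a
member of $\I_\rho$.
\end{theorem}
\begin{proof}
Let $\U$ be a clustered $P_{\aleph_2}$-point. We will define $\aleph_1$
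two-colorings of $\w$, and obtain the required member of $\I_\rho$ from a set in
$\U$ on which each of them is eventually constant.

We construct, by induction on $\beta<\w_1$, functions
$a_\beta,b_\beta,c_\beta\in\NN$ with
$$t<a_\beta(t)<b_\beta(t)<c_\beta(t)\qquad(t\in\w).$$
For $\alpha<\beta$ and $t=\rho(\alpha,\beta)$ put
$$L_{\alpha\beta}=[a_\alpha(t),b_\alpha(t)),\qquad
R_{\alpha\beta}=[b_\alpha(t),c_\alpha(t)),\qquad
J_{\alpha\beta}=L_{\alpha\beta}\cup R_{\alpha\beta}.$$
These intervals are known, for all $\alpha<\beta$, when stage $\beta$ is
reached. If $m\in J_{\alpha\beta}$ then $\rho(\alpha,\beta)<m$. So by (a), for
fixed $\beta$ each number belongs to only finitely many of the intervals
$J_{\alpha\beta}$.

Say that $x$ \emph{cuts} an interval $[a,c)$ if $a<x<c$, that is, if the
interval contains both $x-1$ and $x$. Let $C_\beta$ be the set of natural
numbers which cut none of the intervals $J_{\alpha\beta}$, $\alpha<\beta$. Our
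requirements at stage $\beta$ are the following.
\begin{enumerate}
\item[(i)] $c_\alpha(s)\le a_\beta(t)$ whenever $\alpha<\beta$,
$\rho(\alpha,\beta)\le t$ and $s\le t$.
\item[(ii)] All values of $a_\beta$, $b_\beta$ and $c_\beta$ lie in $C_\beta$.
\item[(iii)] For each $U\in\U$, the set $T_\beta(U)$ of all $t$ such that $U$
meets both $[a_\beta(t),b_\beta(t))$ and $[b_\beta(t),c_\beta(t))$ belongs to
$\U$.
\end{enumerate}

Suppose that the construction has been carried out below $\gamma$.

\begin{lemma}\label{nested}
Let $\alpha<\beta<\gamma$. Then:
\begin{enumerate}
\item $R_{\alpha\gamma}\cap J_{\beta\gamma}=R_{\alpha\beta}\cap J_{\beta\gamma}$.
\item $J_{\alpha\gamma}$ is contained in $L_{\beta\gamma}$, or contained in
$R_{\beta\gamma}$, or disjoint from $J_{\beta\gamma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t=\rho(\beta,\gamma)$. If $\rho(\alpha,\gamma)=\rho(\alpha,\beta)$, then
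$R_{\alpha\gamma}=R_{\alpha\beta}$, which gives (1). Also
$J_{\alpha\gamma}=J_{\alpha\beta}$, and by (ii) this interval is cut by none of
$a_\beta(t)$, $b_\beta(t)$, $c_\beta(t)$. This gives (2).

If $\rho(\alpha,\gamma)\ne\rho(\alpha,\beta)$, then by (b) or (c) the larger of
these two numbers is at most $t$. By (i), both $J_{\alpha\gamma}$ and
$J_{\alpha\beta}$ are contained in $[0,a_\beta(t))$, so both are disjoint from
$J_{\beta\gamma}$. Again (1) and (2) follow.
\end{proof}

\begin{lemma}\label{cuts}
The set $C_\gamma$ is infinite.
\end{lemma}
\begin{proof}
Fix $m\in\w$. If $m$ lies in no interval $J_{\beta\gamma}$, then
$m\in C_\gamma$. Otherwise let $\beta<\gamma$ be the largest ordinal with
$m\in J_{\beta\gamma}$, and write $J_{\beta\gamma}=[a,c)$. We check that $c$,
which is greater than $m$, belongs to $C_\gamma$.

If $\alpha\le\beta$, then by Lemma~\ref{nested}(2) the interval
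$J_{\alpha\gamma}$ is contained in $[a,c)$ or disjoint from it. If
$\beta<\alpha<\gamma$, then $J_{\beta\gamma}\not\subseteq J_{\alpha\gamma}$ by
the choice of $\beta$, so the same lemma, with the roles of $\alpha$ and $\beta$
exchanged, shows that the two intervals are disjoint. In no case does
$J_{\alpha\gamma}$ contain both $c-1$ and $c$.
\end{proof}

We can now perform stage $\gamma$. For each $t$, requirement (i) imposes only
finitely many lower bounds on $a_\gamma(t)$, by (a). Using Lemma~\ref{cuts},
choose $a_\gamma(t)\in C_\gamma$ above $t$ and above these bounds. Since $\U$ is
clustered, there is $b_\gamma$ such that
$$\{t:U\cap[a_\gamma(t),b_\gamma(t))\neq\emptyset\}\in\U
\quad\text{for all }U\in\U.$$
Increase $b_\gamma$ so that it exceeds $a_\gamma$ everywhere and takes its
values in $C_\gamma$. Obtain $c_\gamma$ from $b_\gamma$ in the same way. Then
(i)--(iii) hold at $\gamma$, and the construction is complete.

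For $\gamma<\w_1$ define $p_\gamma:\w\to\{0,1\}$ by
$$p_\gamma(m)=|\{\alpha<\gamma: m\in R_{\alpha\gamma}\}| \bmod 2 .$$

\begin{lemma}\label{parity}
If $\beta<\gamma$, $l\in L_{\beta\gamma}$ and $r\in R_{\beta\gamma}$, then
$$p_\gamma(r)-p_\gamma(l)\equiv p_\beta(r)-p_\beta(l)+1 \pmod 2 .$$
\end{lemma}
\begin{proof}
Consider the contribution of each $\alpha<\gamma$ to the left-hand side. As
$l,r\in J_{\beta\gamma}$, Lemma~\ref{nested}(1) shows that the ordinals
$\alpha<\beta$ together contribute $p_\beta(r)-p_\beta(l)$. The ordinal $\beta$
contributes $1$. If $\beta<\alpha<\gamma$, then by Lemma~\ref{nested}(2) the
interval $J_{\beta\gamma}$ is contained in $R_{\alpha\gamma}$ or disjoint from
it, so $\alpha$ contributes $0$.
\end{proof}

We now use twice that $\U$ is a $P_{\aleph_2}$-point. First choose $U\in\U$ on
which every $p_\beta$ is eventually constant. Then, by (iii), choose $T\in\U$
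with $T\as T_\beta(U)$ for all $\beta<\w_1$. For each $\beta$ let $n(\beta)$ be
so large that
$$p_\beta\text{ is constant on }U\sm n(\beta)\qquad\text{and}\qquad
T\sm n(\beta)\subseteq T_\beta(U).$$

We claim that $n$ witnesses $T\in\I_\rho$. If not, there are $\beta<\gamma$ such
that $t=\rho(\beta,\gamma)$ lies in $T$ and exceeds both $n(\beta)$ and
$n(\gamma)$. Then $t\in T_\beta(U)$, so we can pick $l\in U\cap L_{\beta\gamma}$
and $r\in U\cap R_{\beta\gamma}$. Both are greater than $t$, and therefore
$p_\beta(l)=p_\beta(r)$ and $p_\gamma(l)=p_\gamma(r)$. This contradicts
Lemma~\ref{parity}.
\end{proof}

\begin{corollary}\label{exists}
There is an ultrafilter none of whose coarsenings is a clustered
$P_{\aleph_2}$-point.
\end{corollary}
\begin{proof}
Fix a $\rho$-function $\rho$. By Lemma~\ref{ideal}(1) there is an ultrafilter
$\W$ disjoint from $\I_\rho$. By Lemma~\ref{ideal}(2), each coarsening $\pi(\W)$
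is disjoint from $\I_{\pi\circ\rho}$. Apply Theorem~\ref{meets} to the
$\rho$-function $\pi\circ\rho$.
\end{proof}

\section{Inconsistency results}

\begin{theorem}\label{main}
If $\fr<\fs$, then $\fb=\fr=\fu=\aleph_1$.
\end{theorem}
\begin{proof}
Assume that $\fr<\fs$, so that $\fb\le\fr<\fs\le\fd$. The next two lemmas follow
the lines of the analysis of this inequality in \cite{BM}. We prove them in the
form needed here.

\begin{lemma}\label{simple}
There is a simple $P_\fb$-point. In particular, $\fb=\fr=\fu$.
\end{lemma}
\begin{proof}
Let $\cR$ be an unsplittable family of size $\fr$, and let
$\langle T_\xi:\xi<\fb\rangle$ be as in Lemma~\ref{folk}(4). There are fewer
than $\fs$ sets
$$S_{R,\xi}=\{n:\nu_R(n)<\nu_{T_\xi}(n)\}\qquad(R\in\cR,\ \xi<\fb),$$
so some infinite $X$ is split by none of them. Put $\pi(n)=|X\cap[0,n]|$.

Let $R\in\cR$. By Lemma~\ref{folk}(1) there is $\xi$ such that
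$X\cap S_{R,\xi}$ is infinite, and then $X\as S_{R,\xi}$. If $m\in T_\xi$ is
large enough and $x=\max(X\cap[0,m])$, then
$$x\le\nu_R(x)<\nu_{T_\xi}(x)\le m .$$
Since $\pi$ is constant on $[x,m]$, we get $\pi(m)\in\pi[R]$. Thus
$\pi[T_\xi]\as\pi[R]$.

For each $A\subseteq\w$, some $R\in\cR$ is almost contained in $\pi^{-1}[A]$ or
in its complement. Hence some $\pi[T_\xi]$ is almost contained in $A$ or in
$\w\sm A$. So the $\as$-decreasing sequence of infinite sets
$\langle\pi[T_\xi]:\xi<\fb\rangle$ generates an ultrafilter.
\end{proof}

\begin{lemma}\label{dichotomy}
Every ultrafilter has a coarsening which is a simple $P_\fb$-point or a
$P_{\fb^+}$-point.
\end{lemma}
\begin{proof}
Let $\langle U_\xi:\xi<\fb\rangle$ generate a simple $P_\fb$-point $\U$, and let
$\W$ be any ultrafilter.

Suppose first that there is $g$ with $\nu_{U_\xi}\le_\W g$ for all $\xi$. Let
$\pi$ be given by Lemma~\ref{folk}(3) for $\W$ and $g$. Then $\pi(\W)$ contains
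all the sets $\pi[U_\xi]$, so it equals the simple $P_\fb$-point $\pi(\U)$.

Suppose now that there is no such $g$. Then for each infinite $X$ there is $\xi$
with $\nu_X\le_\W\nu_{U_\xi}$. Let $\pi_\xi$ be given by Lemma~\ref{folk}(3) for
$\W$ and $\nu_{U_\xi}$. We show that some $\pi_\xi(\W)$ is a $P_{\fb^+}$-point.
Otherwise, for each $\xi<\fb$ choose $\cF_\xi\subseteq\pi_\xi(\W)$ of size
$\le\fb$ such that no set in $\pi_\xi(\W)$ is almost contained in all members of
$\cF_\xi$. As $\fb<\fs$, there is an infinite $X$ which is split by none of the
sets
$$\pi_\xi^{-1}[A]\qquad(\xi<\fb,\ A\in\cF_\xi).$$
Take $\xi$ with $\nu_X\le_\W\nu_{U_\xi}$, so that $\pi_\xi[X]\in\pi_\xi(\W)$.
For each $A\in\cF_\xi$, the set $\pi_\xi[X]$ is almost contained in $A$ or
almost disjoint from $A$. The latter is impossible, since both sets belong to
$\pi_\xi(\W)$. This contradicts the choice of $\cF_\xi$.
\end{proof}

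Since $\fb<\fd$, the ultrafilters of both kinds in Lemma~\ref{dichotomy} are
clustered, by Lemma~\ref{clustered}. If $\fb\ge\aleph_2$, they are also
$P_{\aleph_2}$-points, contrary to Corollary~\ref{exists}. So $\fb=\aleph_1$,
and the theorem follows from Lemma~\ref{simple}.
\end{proof}

\begin{corollary}\label{character}
Every $P_{\aleph_2}$-point has character at least $\fs$.
\end{corollary}
\begin{proof}
Suppose that $\U$ is a $P_{\aleph_2}$-point of character $<\fs$. Then $\fr<\fs$,
so by Theorem~\ref{main} there is an unbounded family $F$ of $\aleph_1$
nondecreasing functions. Since $\aleph_1<\fs\le\fd$, Lemma~\ref{folk}(2) gives
$g$ with $f<_\U g$ for all $f\in F$. Some $X\in\U$ is almost contained in all
the sets $\{n:f(n)<g(n)\}$, $f\in F$. This contradicts Lemma~\ref{folk}(1).
\end{proof}

\begin{theorem}\label{two}
Let $\kappa<\lambda$ be uncountable regular cardinals. If there are a simple
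$P_\kappa$-point and a $P_\lambda$-point, then $\kappa=\aleph_1$. In particular,
at most one cardinal above $\aleph_1$ is the character of a simple $P$-point.
\end{theorem}
\begin{proof}
Given fewer than $\lambda$ sets, a $P_\lambda$-point has a member which is split
by none of them. Hence $\kappa<\lambda\le\fs$. By Corollary~\ref{character}, a
simple $P_\kappa$-point cannot be a $P_{\aleph_2}$-point, so $\kappa=\aleph_1$.
\end{proof}

\begin{rem}
1. The exceptional value $\aleph_1$ in Theorems~\ref{main} and~\ref{two} does
occur, by \cite{BS87} and \cite{BrM}. The hypothesis of Theorem~\ref{main}
cannot be weakened to $\fr<\fd$ or to $\fb<\fs$, by \cite{BS89} and \cite{BF}.
Our argument concerns only the smaller of the two cardinals, and puts no bound
on $\fs$ or on $\lambda$.\\
2. The covering numbers of the meager and null ideals are at most $\fr$
\cite{Blass}. Thus $\fs\le\fr$ holds whenever the real line is not the union of
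$\aleph_1$ meager sets, and also whenever it is not the union of $\aleph_1$ null
sets.
\end{rem}

\end{document}
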